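# The Whitham branch is a single curve with infinitely many turning points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the even, single-crested travelling waves of the Whitham equation, for every period and in the solitary case. They form one curve, parametrized by the distance from the crest to the stagnation level. In particular, the highest wave is unique. The curve is analytic and converges to the highest wave, and along it the speed crosses the speed of the highest wave infinitely often. Every periodic branch carries infinitely many period-doubling bifurcations. No computer assistance is used.

## 1. Results

Let $L=K*$ be the Fourier multiplier with symbol $m(\xi)=(\tanh\xi/\xi)^{1/2}$. The steady Whitham equation is
$$\mu\varphi-\varphi^2-L\varphi=0. \tag{1}$$
Fix $P\in(0,\infty]$ and put $\ell=P/2$. A **$P$-wave** is a solution $(\varphi,\mu)$ with $\varphi$ continuous, even, nonconstant and nonincreasing on $(0,\ell)$, such that

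- $\varphi$ is $P$-periodic and $\mu\le1$, if $P<\infty$;
- $\varphi(x)\to0$ as $x\to\infty$, if $P=\infty$.

The condition $\mu\le 1$ only removes the Galilean symmetry $(\varphi,\mu)\mapsto(\varphi+1-\mu,2-\mu)$. The **crest gap** of a wave is
$$a=\mu/2-\varphi(0).$$
A wave is *highest* if $a=0$. Set $a_P=\frac12m(2\pi/P)$, so that $a_\infty=\frac12$.

### Previous results

Ehrnström and Kalisch [EK] continued the small $2\pi/k$-periodic waves to a global curve that blows up, approaches the boundary of the admissible set, or closes into a loop. They observed one turning point numerically.

Ehrnström and Wahlén [EW] proved, for every $P<\infty$, that a subsequence along the curve converges to a highest wave of exact regularity $C^{1/2}$. Truong, Wahlén and Wheeler [TWW] proved the solitary analogue. Other constructions of large solitary waves are given in [ENW, AES]. Ehrnström, Mæhlen and Varholm [EMV] found the leading term at the cusp, and Lien [Li] extended this to all derivatives.

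Enciso, Gómez-Serrano and Vergara [EGV] constructed, with computer assistance, a convex and locally unique highest wave of period $2\pi$. They have also announced in lectures its uniqueness among monotone highest waves. Cadiot [Ca] gave computer-assisted proofs of existence and local uniqueness for certain smooth solitary waves.

To my knowledge, the following questions have remained open. Are there single-crested waves off the branch? Can the branch split? Is the highest wave unique for general $P$? How does the branch approach it?

### New results

For $P<\infty$, let $H$ be the space of even $P$-periodic $L^2_{\rm loc}$ functions, and let $X$ consist of its continuous elements, with the supremum norm. For $P=\infty$, let $H=L^2_{\rm even}(\mathbb R)$ and $X=H\cap C_0(\mathbb R)$, with the sum of the two norms.

**Theorem 1 (classification).** *Let $P\in(0,\infty]$.*

1. *For each $a\in[0,a_P)$ there is exactly one $P$-wave $(\varphi_a,\mu(a))$ with crest gap $a$. There are no other $P$-waves.*
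2. *The map $a\mapsto(\varphi_a,\mu(a))\in X\times\mathbb R$ is continuous on $[0,a_P)$ and real analytic on $(0,a_P)$. For $a>0$ the wave is smooth, and every solution of (1) near it in $X\times\mathbb R$ lies on this curve.*
3. *As $a\uparrow a_P$, we have $\|\varphi_a\|_\infty\to0$ and $\mu(a)\to2a_P$. As $a\downarrow0$, $\varphi_a$ converges to the unique highest wave $\varphi_0$ in $C^\gamma$ for every $\gamma<\frac12$.*

**Theorem 2 (oscillation).** *Let $P\in(0,\infty]$.*

1. *The function $\mu(a)-\mu(0)$ changes sign at a sequence of points tending to $0$. Thus the branch has infinitely many turning points, and infinitely many distinct smooth $P$-waves have exactly the speed of the highest wave.*
2. *For $a>0$, the linearization $\mu(a)-2\varphi_a-L$ has a nontrivial kernel in $H$ if and only if $\mu'(a)=0$, and the kernel is then one-dimensional. The Morse index is finite and tends to infinity as $a\downarrow0$.*
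3. *If $P<\infty$, there are $a_j\downarrow0$ such that each $(\varphi_{a_j},\mu(a_j))$ is a uniform limit of even $2P$-periodic solutions of (1) that are not $P$-periodic.*

So all constructions of $P$-waves produce points of the same curve. For $P=2\pi$, the whole branch of [EK] converges to the convex wave of [EGV]. We do not address convexity for other periods.

The main step is Proposition 5, a uniqueness statement for a linear equation. Its solitary case follows from a version of the monotonicity formula of Cabré–Sire [CS] and Frank–Lenzmann–Silvestre [FLS]. For periodic waves that formula leaves an uncontrolled term at the trough. We use instead the multiplier $\cot(\pi x/P)$ and a comparison between two boundary value problems.

Deducing bifurcations from an unbounded Morse index is an idea of Plotnikov [Pl] and Buffoni–Dancer–Toland [BDT] from the Euler water wave problem.

## 2. Preliminaries

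We use three known facts about $L$; see [EW, §2]. All Hölder spaces consist of bounded functions on $\mathbb R$.

**(K1)** There is a probability measure $\nu$ on $[\pi/2,\infty)$ such that
$$L=\int L_s\,d\nu(s),\qquad L_s=s^2(s^2-\partial_x^2)^{-1}=\tfrac s2e^{-s|\cdot|}* .$$
Indeed, $m(\sqrt\lambda)^2=\sum_{n\ge1}2/(\lambda+(n-\frac12)^2\pi^2)$ is a Stieltjes function, hence so is its square root [SSV, Ch. 7]. That root is holomorphic off $(-\infty,-\pi^2/4]$, equals $1$ at $0$, and vanishes at infinity. In particular $K>0$, $\int K=1$, and away from $0$ the kernel is smooth with exponentially decaying derivatives.

**(K2)** The function $K(x)-(2\pi|x|)^{-1/2}$ is bounded, because $m-|\xi|^{-1/2}\in L^1$.

**(K3)** The operator $L$ is bounded from $L^\infty$ to $C^{1/2}$, and from $C^\gamma$ to $C^{\gamma+1/2}$ if $\gamma>0$ and $2\gamma\notin\mathbb Z$.

Let $D$ and $D_s$ denote the actions of $L$ and $L_s$ on odd functions ($P$-periodic if $P<\infty$), regarded as functions on $(0,\ell)$. Then $D_s=s^2(s^2-\partial_x^2)^{-1}$ with Dirichlet conditions. Hence $D$ has a strictly positive symmetric kernel. On $L^2(0,\ell)$ it is a nonnegative operator of norm $2a_P$.

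We use Schur's test in the following form. If $k(x,y)\ge0$ is symmetric, $w>0$ a.e., and $\int k(x,y)w(y)\,dy\le S(x)w(x)$, then
$$\iint k(x,y)|g(x)g(y)|\,dx\,dy\le\int Sg^2 .$$

With $u=\mu/2-\varphi$ and $B=\mu(2-\mu)/4$, equation (1) becomes
$$u^2=Lu-B. \tag{2}$$
A **profile** is a bounded, continuous, even, nonconstant solution of (2), for some constant $B$, that is nondecreasing on $(0,\ell)$ and is $P$-periodic if $P<\infty$.

**Lemma 3.** *Let $u$ be a profile and $a=u(0)$.*

(a) *We have $0\le u\le1$, and $u$ is smooth where it is positive. For $\gamma<\frac12$, $\|u\|_{C^\gamma}$ is bounded independently of $u$ and $P$.*

(b) *We have $u'>0$ a.e. on $(0,\ell)$, and*
$$\langle Dg,g\rangle\le\int_0^\ell 2ug^2\qquad\text{for all } g\in L^2(0,\ell). \tag{3}$$

(c) *We have $a<a_P$. If $P=\infty$, then $\mu=2u(\infty)>1$, and $\varphi=\mu/2-u$ is integrable with*
$$\int\varphi^2=(\mu-1)\int\varphi. \tag{4}$$

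*Proof.* (a) On $(0,\ell)$ we have $(u^2)'=D(du)>0$. Since $u$ is nondecreasing and $u^2$ is strictly increasing, $a\ge0$. From $u(x)^2-a^2=Lu(x)-Lu(0)\le u(\ell)-a$ we get $u(\ell)+a\le1$.

Next, $|u(x)-u(y)|^2\le|Lu(x)-Lu(y)|$. As in [EK], (K3) then gives uniform Hölder bounds with exponents $\frac14,\frac38,\frac7{16},\dots$. Since $K$ is smooth away from $0$, (K3) localizes. Bootstrapping $u=(Lu-B)^{1/2}$ gives smoothness on $\{u>0\}$.

(b) By (a) and monotonicity, $u$ is locally absolutely continuous, and $2uu'=Du'>0$. Apply Schur's test with $w=u'$.

(c) If $P<\infty$, test $2uu'=Du'$ against $\sin(\pi x/\ell)$. This gives $\int_0^\ell(u-a_P)u'\sin(\pi x/\ell)\,dx=0$, so $a<a_P$.

If $P=\infty$, letting $x\to\infty$ in (2) shows that $(\varphi,\mu)$ solves (1). Since $|(L_s\varphi)'|\le sL_s\varphi$, dominated convergence gives
$$\int_0^r\big(\varphi^2-(\mu-1)\varphi\big)=\int_0^r(\varphi-L\varphi)=-\int s^{-2}(L_s\varphi)'(r)\,d\nu(s)\longrightarrow0$$
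as $r\to\infty$. Because $\varphi$ is positive and tends to $0$, this forces $\mu>1$, $\varphi\in L^1$ and (4). By (4), $\varphi(0)>\mu-1$. Hence $a<1-\mu/2<\frac12$. ∎

For $P<\infty$, averaging (2) shows that $B$ is the mean of $u-u^2$, so $0<B<\frac14$. Therefore profiles correspond bijectively to $P$-waves, with
$$\mu=1-\sqrt{1-4B}<1\quad(P<\infty),\qquad \mu=1+\sqrt{1-4B}>1\quad(P=\infty). \tag{5}$$

## 3. Uniqueness for the linear equation

In this section $u_1,u_2$ are profiles with the same $P$, possibly equal, and $S=u_1+u_2$. We study the equation
$$Sv-Lv=c,\qquad c\text{ a constant}. \tag{6}$$
By (2), the difference $u_1-u_2$ is a solution.

Let $\mathcal W$ be the Banach algebra of locally absolutely continuous functions with finite norm $\|v\|_\infty+\sup_x\int_x^{x+1}|v'|$. It contains all profiles. Convolution with $k\in L^1$ has norm at most $\|k\|_1$ on $\mathcal W$, and also on the space $L^2_{\rm uloc}$ of uniformly locally square integrable functions.

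**Lemma 4.** *Suppose $S(0)>0$ and $v\in L^2_{\rm uloc}$ solves (6). Then $v\in\mathcal W\cap C^{3/8}$. If $v(0)=0$, then $v=O(|x|^{7/8})$.*

*Proof.* Write $K=k_1+k_2$ with $k_2\in C_c^\infty$ and $\|k_1\|_1$ small. Then
$$v-S^{-1}(k_1*v)=S^{-1}(k_2*v+c)\in\mathcal W .$$
The operator $v\mapsto S^{-1}(k_1*v)$ is a contraction on both $\mathcal W$ and $L^2_{\rm uloc}$, so $v\in\mathcal W$. By (K3), $v=(Lv+c)/S\in C^{3/8}$, and then $Sv=Lv+c\in C^{7/8}$. ∎

**Proposition 5.** *Let $v\in\mathcal W$ be an even solution of (6) that is $P$-periodic if $P<\infty$, and has a limit at infinity if $P=\infty$. If $S(0)=0$, assume also that $v=u_1-u_2$. Then $v(0)=0$ implies $v\equiv0$.*

### 3.1. The solitary case

**Lemma 6.** *For any $P$, let $v\in\mathcal W$ be an even solution of (6) with $v(0)=0$. Then for $0<r<\infty$,*
$$\int_0^rS'v^2+S(r)v(r)^2\le\int (L_sv)(r)^2\,d\nu(s).$$

*Proof.* The function $\psi=L_sv$ is even and $C^2$, and $v=\psi-s^{-2}\psi''$. Hence
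$$2\int_0^rv\psi'=\psi(r)^2-s^{-2}\psi'(r)^2-\psi(0)^2\le\psi(r)^2 .$$
Integrate against $\nu$; Fubini's theorem applies because $\|L_sv\|_{\mathcal W}\le\|v\|_{\mathcal W}$. Finally use $2v(Lv)'=2v(Sv)'=(Sv^2)'+S'v^2$. ∎

For $P=\infty$, letting $r\to\infty$ gives
$$\int_0^\infty S'v^2+(S(\infty)-1)\,v(\infty)^2\le0 .$$
By Lemma 3, $S'>0$ a.e. and $S(\infty)>1$. This proves Proposition 5 for $P=\infty$.

### 3.2. A comparison lemma

Let $P<\infty$. For the rest of this section we rescale $x$ so that $\ell=\pi$. This only dilates $K$ and $\nu$.

On $(0,\pi)$ define
$$M_s=s^2\left(s^2+\tfrac34-\partial_x^2\right)^{-1},$$
with a Dirichlet condition at $0$ and a Neumann condition at $\pi$. Its kernel is symmetric and positive. Its eigenfunctions are $\sin((j-\frac12)x)$, $j\ge1$, with eigenvalues $s^2/(s^2+j^2-j+1)$. Put $M=\int M_s\,d\nu(s)$.

**Lemma 7.** *For every measurable $\zeta$ on $(0,\pi)$,*
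$$\iint M(x,y)|\zeta(x)\zeta(y)|\,dx\,dy\le\int_0^\pi S\zeta^2 .$$

*Proof.* **Step 1: an invariant cone.** Take either $e=\sin x$ with Dirichlet conditions, or $e=\sin(x/2)$ with the mixed conditions above. In both cases $e''=-\kappa e$ with $\kappa>0$. Let $\tau>0$ and $g\in L^2$, and let $Z\in H^2(0,\pi)$ solve $-Z''+\tau Z=g$ with the chosen boundary conditions. We claim that if $g/e$ is nonnegative and nonincreasing, then so is $Z/e$.

The maximum principle gives $Z\ge0$. The function $p=Z'e-Ze'=e^2(Z/e)'$ vanishes at $0$ and $\pi$, and
$$p'=e^2\big[(\tau+\kappa)Z/e-g/e\big].$$
On a component of $\{p>0\}$ the bracket is increasing, so $p'$ can change sign only from negative to positive. This is impossible, since $p$ vanishes at both ends of the component. Hence $p\le0$, as claimed.

**Step 2: a supersolution for $D$.** Let $\varepsilon>0$, $S_\varepsilon=S+\varepsilon$ and $T=S_\varepsilon^{-1}D$. Averaging (3) for $u_1$ and $u_2$ gives $\langle Dg,g\rangle\le\int Sg^2$. So $T$ is a nonnegative self-adjoint operator on $L^2(S_\varepsilon dx)$, of norm at most $\max(S/S_\varepsilon)<1$.

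By Step 1, and because $S$ is nondecreasing, $T$ preserves the closed convex cone of those $g\in L^2$ for which $g/\sin x$ is nonnegative and nonincreasing. Therefore
$$w=\sum_{n\ge0}T^n(\sin x)$$
belongs to this cone. It satisfies $w>0$ and $Dw\le S_\varepsilon w$.

**Step 3: a supersolution for $M$.** Put $\zeta_0=w/\cos(x/2)$. Then $\zeta_0\in L^2$, since $w\le C\sin x$ near $\pi$. Moreover $\zeta_0/\sin(x/2)=2w/\sin x$ is nonincreasing.

Let $Z=M_s\zeta_0$ and $W=Z\cos(x/2)$. Then $W(0)=W(\pi)=0$, and
$$-W''+s^2W=s^2w+\Big(Z'\sin\frac x2-\frac12Z\cos\frac x2\Big)\le s^2w ,$$
by Step 1 with $e=\sin(x/2)$. The maximum principle gives $W\le D_sw$. Integrating against $\nu$,
$$M\zeta_0\le \frac{Dw}{\cos(x/2)}\le S_\varepsilon\zeta_0 .$$
Schur's test and $\varepsilon\to0$ prove the lemma for $\zeta\in L^2$. Monotone convergence gives the general case. ∎

### 3.3. Proof of Proposition 5 in the periodic case

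On $(0,\pi)$ put
$$\zeta=\frac{v}{2\sin(x/2)},\qquad \eta=v\cot\frac x2=2\zeta\cos\frac x2 .$$

**Integrability.** We claim that
$$\zeta\in L^1,\qquad Sv^2=O(x^{9/8}),\qquad\int_0^\pi|\eta|\,D|v'|<\infty. \tag{7}$$
If $S(0)>0$, then $v=O(x^{7/8})$ by Lemma 4. In particular $\eta\in L^4$. The periodized kernel lies in $L^{4/3}$ by (K2), so $D|\eta|$ is bounded. The last integral in (7) equals $\int|v'|\,D|\eta|$ and is finite.

If $S(0)=0$, then $|v|\le S=O(x^{3/8})$, so $\zeta$ and $\eta$ are $O(x^{-5/8})$. Also $D|v'|\le DS'=F'$, where $F=u_1^2+u_2^2=O(x^{3/4})$. Integration by parts gives $\int_0^\pi x^{-5/8}F'<\infty$. This proves (7) in both cases.

We now multiply the differentiated equation $(Sv)'=Dv'$ by $\eta$ and integrate.

**The local side.** We have $\eta(Sv)'=\frac12\cot(x/2)\big((Sv^2)'+S'v^2\big)$. Integrate by parts. The boundary term vanishes at $\pi$, and also at $0$ by (7). Thus
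$$\int_0^\pi\eta\,(Sv)'=\int_0^\pi(S+S'\sin x)\,\zeta^2. \tag{8}$$
Here $\int S\zeta^2<\infty$ by (7).

**The nonlocal side.** Let $t_j=\frac2\pi\int_0^\pi\zeta\sin((j-\frac12)x)\,dx$. For $j\ge1$ the product formulas give
$$\frac2\pi\int_0^\pi\eta\sin jx\,dx=t_j+t_{j+1},\qquad\frac2\pi\int_0^\pi v\cos jx\,dx=t_{j+1}-t_j .$$
Fix $s$ and put $\omega_j=js^2/(s^2+j^2)$. Then
$$D_sv'=(L_sv)'=\sum_{j\ge1}\omega_j(t_j-t_{j+1})\sin jx .$$
The series converges uniformly, since both factors in the coefficients are square summable. Because $s^2/(s^2+j^2)$ decreases in $j$,
$$\omega_j-\omega_{j-1}\le\frac{s^2}{s^2+j^2}\le\frac{s^2}{s^2+j^2-j+1}.$$
Summation by parts, with $\omega_0=0$, now gives
$$\int_0^\pi\eta\,D_sv'=\frac\pi2\sum_{j\ge1}\omega_j(t_j^2-t_{j+1}^2)\le\frac\pi2\sum_{j\ge1}\frac{s^2t_j^2}{s^2+j^2-j+1}=\iint M_s(x,y)\zeta(x)\zeta(y)\,dx\,dy.$$
The last equality holds for $\zeta\in L^1$ because the eigenfunction expansion of the kernel of $M_s$ converges uniformly.

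Integrate against $\nu$, which (7) permits, and apply Lemma 7:
$$\int_0^\pi\eta\,Dv'\le\int_0^\pi S\zeta^2 .$$
Together with (8), this yields $\int_0^\pi S'\zeta^2\sin x\,dx\le0$. Since $S'>0$ a.e., $v\equiv0$. ∎

## 4. Proof of Theorem 1

### Uniqueness

Lemma 3 shows that every crest gap lies in $[0,a_P)$, and that waves with $a>0$ are smooth. If two profiles agree at $0$, they coincide, by Proposition 5 applied to their difference.

### Existence for $P<\infty$

Fix $a\in[0,a_P)$. Let $\mathcal A$ be the closed convex set of $u\in X$ that are nondecreasing on $[0,\ell]$ and satisfy $u(0)=a$ and $u\le1$. Define
$$\Phi u=\big(a^2+Lu-Lu(0)\big)^{1/2}.$$
Since $D$ has a positive kernel and $a^2+1-a\le1$, $\Phi$ maps $\mathcal A$ to itself. It is continuous, and its image is bounded in $C^{1/4}$, hence precompact. We must avoid the constant fixed point.

Consider the continuous linear functional
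$$\beta(u)=-\frac\pi\ell\int_0^\ell u\cos\frac{\pi x}\ell\,dx=\int_0^\ell\sin\frac{\pi x}\ell\,du(x).$$
For $u\in\mathcal A$,
$$2a_P\,\beta(u)=\beta\big((\Phi u)^2\big)\le2\,(\Phi u)(\ell)\,\beta(\Phi u). \tag{9}$$
If $u_n\in\mathcal A$ and $\beta(u_n)\to0$, then $u_n-u_n(\ell/2)\to0$ boundedly and pointwise on $(0,\ell)$. Hence $(\Phi u_n)(\ell)\to a<a_P$. So for small $\delta>0$, the inequality $\beta(u)\le\delta$ implies $(\Phi u)(\ell)\le a_P$.

By (9), $\beta(\Phi u)\ge\beta(u)$ if $\beta(u)\le\delta$, and $\beta(\Phi u)\ge a_P\delta$ otherwise. Thus $\Phi$ preserves $\{u\in\mathcal A:\beta(u)\ge a_P\delta\}$, which is nonempty for small $\delta$. Schauder's theorem gives a nonconstant fixed point. It is a profile with $u(0)=a$.

### Existence for $P=\infty$, and continuity

Let $u_n$ be profiles with $u_n(0)\to a$. Suppose that either all have the same $P$, or their periods tend to $P=\infty$. (Long-period limits were used in [ENW].)

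By Lemma 3(a), a subsequence converges locally uniformly to a solution $u$ of (2), and the constants $B_n$ converge to $B$. The limit is a profile or the constant $a$. Inequality (3) passes to the limit for $g\in C_c^\infty(0,\ell)$. If $u\equiv a$, it gives $2a\ge\|D\|=2a_P$. Therefore $u$ is a profile when $a<a_P$. When $a=a_P$, it is constant by Lemma 3(c).

Taking $u_n(0)=a<\frac12$ and periods tending to infinity proves existence for $P=\infty$. Part 1 is proved. Write $u_a=\mu(a)/2-\varphi_a$.

Now fix $P$. The same compactness argument, uniqueness and (5) show that $\mu(a)$ is continuous and that $\varphi_a$ is continuous in $a$ for locally uniform convergence. They also give the limits as $a\uparrow a_P$. For $P=\infty$ these convergences are uniform on $\mathbb R$, because the waves are positive and decrease to zero.

For $P=\infty$ we also need continuity in $L^2$. Let $a_n\to a<\frac12$. There is $r$ such that $\varphi_{a_n}\le\frac12(\mu(a_n)-1)$ on $\{|x|\ge r\}$ for all large $n$. Then (4) gives $\frac12(\mu(a_n)-1)\int\varphi_{a_n}\le2r$. Uniform convergence and this $L^1$ bound imply convergence in $L^2$.

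Interpolation with the uniform Hölder bounds completes part 3.

### Analyticity

For $0<a<a_P$ and $0\le b<a_P$, put
$$S=u_a+u_b,\qquad\rho=\tfrac12(\varphi_a+\varphi_b),\qquad\bar\mu=\tfrac12(\mu(a)+\mu(b)).$$
Then $S=\bar\mu-2\rho\ge a$, and $\bar\mu\neq1$ by (5). Define
$$A_{a,b}=S-L,\qquad \mathcal T_{a,b}(y,\sigma)=\big(A_{a,b}\,y+\sigma\rho,\ \sigma/2-y(0)\big).$$

**Lemma 8.** *The operator $A_{a,b}$ is bounded and self-adjoint on $H$, its essential spectrum lies in $(0,\infty)$, and its kernel lies in $X$. The operator $\mathcal T_{a,b}$ is an isomorphism of $X\times\mathbb R$.*

*Proof.* If $P<\infty$, then $L$ is compact on $H$ and on $X$. If $P=\infty$ and $\lambda\le0$, write
$$A_{a,b}-\lambda=\frac{S-\lambda}{\bar\mu-\lambda}\,(\bar\mu-\lambda-L)-\frac{2\rho}{\bar\mu-\lambda}\,L .$$
On both spaces the first term is invertible, since $\|L\|\le1<\bar\mu$. The second is compact, since $\rho\in C_0$ and $K\in L^1$. So in either case $A_{a,b}-\lambda$ is Fredholm of index zero on $H$ and on $X$ for all $\lambda\le0$. Elements of the kernel in $H$ are uniformly continuous by Lemma 4, hence belong to $X$.

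It follows that $\mathcal T_{a,b}$ is Fredholm of index zero. Suppose $\mathcal T_{a,b}(y,\sigma)=0$. Then $v=\sigma/2-y$ satisfies
$$v(0)=0,\qquad Sv-Lv=\tfrac12\sigma(\bar\mu-1).$$
Lemma 4 and Proposition 5 give $v=0$. Since $\bar\mu\ne1$, we get $\sigma=0$ and then $y=0$. ∎

The polynomial map
$$G(\varphi,\mu)=\big(\mu\varphi-\varphi^2-L\varphi,\ \mu/2-\varphi(0)\big)$$
on $X\times\mathbb R$ has derivative $\mathcal T_{a,a}$ at $(\varphi_a,\mu(a))$. For $a>0$ it is therefore a local analytic diffeomorphism there. Our curve is continuous and satisfies $G(\varphi_a,\mu(a))=(0,a)$. Hence it is analytic and contains all nearby solutions. This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

We use the main theorem of [EMV], specialized to the Whitham kernel. It states that a bounded, continuous, even, nonnegative solution of (2) with $u(0)=0$, which is $C^1$ and increasing for small $x>0$, satisfies
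$$\lim_{x\to0}u(x)/|x|^{1/2}=\sqrt{\pi/8}. \tag{10}$$
By Lemma 3 this applies to $u_0$.

For $P<\infty$, let $H^-$ be the space of even $L^2_{\rm loc}$ functions with $g(x+P)=-g(x)$, and let $X^-$ consist of its continuous elements. Inner products in this section are taken over $(-\ell,\ell)$.

**Lemma 9.** *The form $q(g,h)=\langle(2u_0-L)g,h\rangle$ is negative definite on subspaces of $H$ of arbitrarily large dimension. If $P<\infty$, the same holds in $H^-$.*

*Proof.* Let $g_\delta=\delta^{-3/4}\mathbf 1_{[-\delta,\delta]}$, extended periodically or antiperiodically if $P<\infty$. In each case the relevant kernel is $(2\pi|x|)^{-1/2}+O(1)$ near $0$. By (10),
$$\lim_{\delta\to0}q(g_\delta,g_\delta)=2\sqrt{\frac\pi8}\int_{-1}^1|x|^{1/2}dx-\iint_{[-1,1]^2}\frac{dx\,dy}{\sqrt{2\pi|x-y|}}=\frac83\Big(\sqrt{\frac\pi8}-\frac2{\sqrt\pi}\Big)<0 .$$
For fixed $\delta$ the function $(2u_0-L)g_\delta$ is bounded, so $q(g_\delta,g_\varepsilon)=O(\varepsilon^{1/4})$ as $\varepsilon\to0$. For any $N$ we can therefore choose $\delta_1\gg\dots\gg\delta_N$ so that the matrix $q(g_{\delta_i},g_{\delta_j})$ is strictly diagonally dominant with negative diagonal. ∎

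The Morse index is the number of negative eigenvalues, counted with multiplicity. Since $u_a\to u_0$ uniformly, Lemma 9 shows that the Morse indices of $A_{a,a}$ and $A_{a,0}$ tend to infinity as $a\downarrow0$, on $H$ and on $H^-$.

**Lemma 10.** *Let $A_a$, $0<a<a_P$, be an analytic family of bounded self-adjoint operators with essential spectrum in $(0,\infty)$ and $\dim\ker A_a\le1$. Suppose the Morse index $n(a)$ tends to infinity as $a\downarrow0$. Then a simple eigenvalue passes through zero and changes sign at a sequence of points tending to $0$.*

*Proof.* Let $\Sigma$ be the relatively closed set of $a$ with $\ker A_a\ne0$. Off $\Sigma$, the index is locally constant. Near $a_*\in\Sigma$, analytic perturbation theory gives a simple analytic eigenvalue $\lambda(a)$ with $\lambda(a_*)=0$, while the remaining spectrum stays away from $0$. Thus, near $a_*$,
$$n(a)=n(a_*)+\mathbf 1_{\{\lambda(a)<0\}} .$$
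By analyticity, the interior of $\Sigma$ is relatively closed. If it were nonempty, $\Sigma$ would be the whole interval and $n$ would be constant. Hence $\Sigma$ is discrete. The index differs on the two sides of a point of $\Sigma$ only when $\lambda$ changes sign there. Since $n(a)\to\infty$, such points accumulate at $0$. ∎

### Parts 1 and 2

We treat the two analytic families $b=a$ and $b=0$ together. Write $A_a$, $\mathcal T_a$, $\rho_a$ for the corresponding objects, and let $(y_a,\sigma_a)=\mathcal T_a^{-1}(0,1)$. Thus
$$A_ay_a+\sigma_a\rho_a=0,\qquad\sigma_a/2-y_a(0)=1. \tag{11}$$
Differentiating $G(\varphi_a,\mu(a))=(0,a)$, or subtracting its instances at $a$ and $0$, shows that
$$\sigma_a=\mu'(a)\quad\text{if } b=a,\qquad\qquad\sigma_a=\frac{\mu(a)-\mu(0)}a\quad\text{if } b=0 .$$

If $A_ay=0$, then $\mathcal T_a(y,0)=(0,-y(0))$, so $(y,0)=-y(0)\,(y_a,\sigma_a)$. Together with (11), this shows that $\ker A_a\ne0$ exactly when $\sigma_a=0$, and that the kernel is then spanned by $y_a$. With $b=a$, this and Lemmas 8 and 9 prove part 2.

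Now take $b=0$ and suppose $\sigma_{a_*}=0$. By surjectivity of $\mathcal T_{a_*}$, we can write $y_{a_*}=A_{a_*}z+\sigma\rho_{a_*}$ for some $(z,\sigma)$. Pairing with $y_{a_*}$ shows that $\langle\rho_{a_*},y_{a_*}\rangle\ne0$.

Let $(\lambda(a),e_a)$ be an analytic eigenpair with $\lambda(a_*)=0$ and $e_{a_*}=y_{a_*}$. Pairing (11) with $e_a$ gives
$$\lambda(a)\,\langle y_a,e_a\rangle=-\sigma_a\,\langle\rho_a,e_a\rangle .$$
Both inner products are continuous and nonzero near $a_*$. So $\sigma_a$ changes sign at $a_*$ if and only if $\lambda$ does.

By Lemma 10, $\mu(a)-\mu(0)$ changes sign at a sequence of points tending to $0$. The waves at these points are smooth and have speed $\mu(0)$ and distinct heights. Between any two of these points, the nonconstant analytic function $\mu$ has a strict local extremum. This proves part 1.

### Part 3

Let $P<\infty$ and consider $A_a=2u_a-L$ on $H^-$. Its essential spectrum is positive because $L$ is compact. By Lemma 4, its kernel lies in $\mathcal W$.

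Let $e$ be in the kernel, with $e(0)=0$. Each $L_se$ is even and antiperiodic, so it vanishes at $\ell$. Lemma 6 with $r=\ell$ gives $e=0$. Hence the kernel has dimension at most one.

Lemma 10 now provides points $a_j\downarrow0$ at which a simple eigenvalue $\lambda(a)$ on $H^-$ changes sign. Fix one such point $a_*$, and let $e$ be a unit vector in the kernel there.

Every even continuous $2P$-periodic function splits uniquely as $y=y^++y^-\in X\oplus X^-$. For $(t,a)$ near $(0,a_*)$, consider the following system for $(y,\sigma,\theta)\in(X\oplus X^-)\times\mathbb R^2$:
$$A_ay+\sigma\varphi_a+t(\sigma y-y^2)=\theta y,\qquad \sigma/2-y^+(0)=0,\qquad\langle y^-,e\rangle=1. \tag{12}$$
At $(t,a)=(0,a_*)$ it has the solution $(e,0,0)$. The linearization there is the direct sum of $\mathcal T_{a_*,a_*}$ and the map
$$(z,\theta)\mapsto\big(A_{a_*}z-\theta e,\ \langle z,e\rangle\big)\qquad\text{on }X^-\times\mathbb R .$$
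The first block is invertible by Lemma 8. The second is injective and Fredholm of index zero, hence also invertible. The implicit function theorem gives a locally unique continuous solution $(y,\sigma,\theta)(t,a)$.

At $t=0$, the second block alone yields a solution with $y\in X^-$ and $\sigma=0$. By local uniqueness, $\theta(0,a)=\lambda(a)$. This function changes sign at $a_*$. The intermediate value theorem therefore gives pairs $(t,a)$ arbitrarily close to $(0,a_*)$ with $t\ne0$ and $\theta(t,a)=0$.

For these pairs, (12) says that $(\varphi_a+ty,\ \mu(a)+t\sigma)$ solves (1). These solutions are even and $2P$-periodic, and they tend to $(\varphi_{a_*},\mu(a_*))$. They are not $P$-periodic, because $y^-\neq0$. ∎
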